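# Partial regularity for weak solutions of the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Brakke-type regularity theorem for the Ricci flow. Our weak solutions are metric flows that satisfy the heat flow inequalities of a noncollapsed supersolution and Perelman's entropy monotonicity, and whose pointed Nash entropy at scale $\tau$ is $O(\tau^{1+\alpha})$ in $L^1_{\rm loc}$ for some $\alpha>0$. No smooth structure, fixed underlying space or approximation by smooth flows is assumed. We show that a weak solution is a smooth Ricci flow near every point of almost Euclidean entropy, and that its singular set is closed and has parabolic Minkowski dimension at most $n-2\alpha$. The result fails for $\alpha=0$. The class contains all uniformly noncollapsed limits of Ricci flows, and its members satisfy the gradient estimate of Haslhofer–Naber on path space.

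## 1 Introduction

### 1.1 Background and overview

Solutions of the Ricci flow
$$\partial_tg_t=-2\,\mathrm{Ric}_{g_t}$$
develop singularities. One therefore wants a notion of solution that makes sense without smoothness, together with a theorem saying that such solutions are classical outside a small set. For mean curvature flow, both were supplied by Brakke [Bra]. For Ricci flow, definitions and regularity theory have developed separately.

On the side of definitions, Haslhofer–Naber [HN] characterized the Ricci flow by a gradient estimate (R2) on path space. They proposed to define weak solutions by this estimate and to develop their structure theory. Synthetic supersolutions were studied by Sturm and Kopfer–Sturm [St, KS]. Further characterizations of solutions are due to Erbar–Li–Schultz [ELS], Flaim–Hupp–Sturm [FHS] and Lakzian [La]; see the survey [E+].

On the side of regularity, Bamler [B1, B2, B3] proved that noncollapsed *limits of smooth Ricci flows* are smooth outside a set of codimension four; see also Fang–Li [FL]. Choi–Haslhofer [CH] showed that these limits, and the three-dimensional singular flows of Kleiner–Lott [KL], satisfy (R2). The $\varepsilon$-regularity theorems behind this theory [HeN, B1] are a priori estimates. Their proofs select a point of almost maximal curvature, so they cannot be applied to an object that is not yet known to be smooth. We are not aware of a partial regularity theorem in the literature for a class of singular Ricci flows defined without reference to smooth flows.

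This paper proves such a theorem. The estimate (R2) by itself does not suffice for $\varepsilon$-regularity. A static flat two-dimensional cone with small angle deficit is almost Euclidean at all points and scales, and it satisfies (R2) away from the tip because Brownian motion misses the tip. We need a condition that detects curvature concentrated in codimension two.

### 1.2 Weak solutions

We work with Bamler's metric flows [B2]. A **metric flow** over $[0,T)$, $T<\infty$, consists of a set $\mathcal X$, a time function $\mathfrak t$, complete separable metrics $d_t$ on the nonempty slices $\mathcal X_t$, and probability measures $\nu_{x;s}$ on $\mathcal X_s$ for $s\le\mathfrak t(x)$. We write
$$P_sf(x)=\int f\,d\nu_{x;s},\qquad \mathrm{Var}_{x;s}(f)=P_sf^2(x)-(P_sf(x))^2 .$$
It is required that $\nu_{x;\mathfrak t(x)}=\delta_x$ and that $P_rP_s=P_s$ for $s\le r$. Moreover, for Borel $f:\mathcal X_s\to[0,1]$ and $t>s$, either $P_sf$ is constant on $\mathcal X_t$ or $\Phi^{-1}(P_sf)$ is $(t-s)^{-1/2}$-Lipschitz there. Here $\Phi$ is the distribution function of the centered Gaussian of variance $2$.

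We always assume that the slices are length spaces and carry measures $m_s$. For $s<\mathfrak t(x)$ we assume that $\nu_{x;s}=K(x;\cdot)\,m_s$ has full support and that $\iint d_s^2\,d\nu_{x;s}\,d\nu_{x;s}\le H(\mathfrak t(x)-s)$.

Similarly to [FL], with $t^+=\max(\mathfrak t(x),\mathfrak t(y))$ we define the parabolic pseudo-distance
$$\varrho(x,y)=\inf\big\{r>0:\ |\mathfrak t(x)-\mathfrak t(y)|\le r^2,\ \ W_1(\nu_{x;s},\nu_{y;s})\le r\text{ for }s=\max(t^+-r^2,0)\big\}.$$
Its open balls are denoted $Q(x,r)$, and $m=m_t\,dt$ is assumed to be a Borel measure. A set is **bounded** if it is $\varrho$-bounded and its times lie in a compact subset of $(0,T)$. The **pointed Nash entropy** is
$$\mathcal N_x(\tau)=-\int\log K(x;\cdot)\,d\nu_{x;\mathfrak t(x)-\tau}-\tfrac n2\log(4\pi e\tau).$$

**Definition 1.1 (Weak solution).** We call $\mathcal X$ an $n$-dimensional **weak solution of the Ricci flow** if there are $\Lambda<\infty$ and $\alpha\in(0,1]$ such that the following hold for all $s<t$ and $x\in\mathcal X_t$.

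* **(W1)** For bounded Lipschitz $f$ on $\mathcal X_s$, with $|\nabla\cdot|$ denoting the local Lipschitz constant,
$$|\nabla P_sf|(x)\le P_s|\nabla f|(x),\qquad \mathrm{Var}_{x;s}(f)\le2(t-s)P_s|\nabla f|^2(x).$$
* **(W2)** $K(x;\cdot)\le\Lambda(t-s)^{-n/2}$ on $\mathcal X_s$, and $\int P_sf\,dm_t\le e^{\Lambda(t-s)}\int f\,dm_s$ for $f\ge0$.
* **(W3)** $\tau\mapsto\mathcal N_x(\tau)$ is nonpositive and nonincreasing.
* **(W4)** For every bounded set $B$, we have $\int_B|\mathcal N_y(\tau)|\,dm(y)=O(\tau^{1+\alpha})$ as $\tau\to0$.

Condition (W1) consists of the estimates (S2) and (S5) of [HN], which characterize supersolutions. Condition (W2) expresses noncollapsing and a lower scalar curvature bound, and (W3) is Perelman's monotonicity. These three conditions allow dense singular sets, as static convex surfaces show.

The equation is encoded in (W4). On a smooth family,
$$\mathcal N_x(\tau)=-\tfrac\tau4\,\mathrm{tr}(\partial_tg+2\,\mathrm{Ric})(x)+O(\tau^2),$$
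and (W4) removes the first term. The idea of selecting solutions among supersolutions by a scalar saturation condition appears, for other functionals, in [FHS, La].

### 1.3 Main results

A point is **regular** if it has a neighborhood that is homeomorphic, preserving time, to a piece of a smooth $n$-dimensional Ricci flow. The homeomorphism must be a local isometry on slices, and must turn the functions $P_sf$ into smooth solutions of the heat equation. As in [B2, §9], these charts make the regular set $\mathcal R$ a Ricci flow spacetime. We put $\mathcal S=\mathcal X_{>0}\setminus\mathcal R$.

**Theorem 1.2 ($\varepsilon$-regularity).** *There is $\varepsilon=\varepsilon(n,H,\Lambda,T,\alpha)>0$ with the following property. Let $\mathcal X$ be a weak solution, let $r^2\le\mathfrak t(x)$, and suppose that*
$$\mathcal N_x(r^2)\ge-\varepsilon .$$
*Then the ball $B(x,\varepsilon r)\subset\mathcal X_{\mathfrak t(x)}$ is relatively compact in $\mathcal R$. Its worldlines extend backwards for time $(\varepsilon r)^2$, and $|\mathrm{Rm}|\le(\varepsilon r)^{-2}$ along them.*

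The constant $\varepsilon$ does not depend on the implicit constants in (W4).

**Theorem 1.3 (Partial regularity).** *Every weak solution is a smooth Ricci flow on the open set $\mathcal R$. Every bounded part of $\mathcal S$ can be covered by $O(r^{-(n-2\alpha)})$ balls $Q(x,r)$. For every $t>0$, the set $\mathcal S\cap\mathcal X_t$ is $m_t$-null and nowhere dense.*

Space-time has parabolic dimension $n+2$, so $\mathcal S$ has codimension at least $2+2\alpha$. The next theorem relates Definition 1.1 to earlier notions.

**Theorem 1.4 (Comparison with other notions).**

1. *A smooth family of closed connected manifolds over $[0,T]$ is a weak solution if and only if it solves the Ricci flow.*
2. *Consider an $\mathbb F$-limit of closed $n$-dimensional Ricci flows over $[-1,T]$, pointed at time $T$, whose Nash entropies have a uniform lower bound at all points and scales. Its restriction to $[0,T)$ is a weak solution, for every $\alpha<1$.*
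3. *On a weak solution, Brownian motion from a regular point $x$ stays in $\mathcal R$ at all positive times. The estimate (R2) of [HN],*
$$|\nabla_x\mathbb E_xF|\le\mathbb E_x|\nabla^\parallel F|,$$
*holds for all smooth cylinder functions $F$ with compact support in $\mathcal R$.*

**Remark 1.5 (Sharpness).** The static round sphere and the flat cones above satisfy (W1)–(W3), and (W4) with $\alpha=0$. So Theorem 1.2 fails for $\alpha=0$. The static flows on $(\mathbb R^k/\pm1)\times\mathbb R^{n-k}$, $k=3,4$, are weak solutions with $2+2\alpha=k$, and they attain the bound of Theorem 1.3. We leave open the borderline condition $o(\tau)$ in (W4). We do not address existence through singularities or compactness of the class.

### 1.4 Ideas of the proof

The excess $e(x,r)$ of the flow is, roughly, the least mass at scale $r$ of the Bochner measure $-(\partial_t-\Delta)|\nabla v|^2$ among normalized caloric maps $v$ into $\mathbb R^n$. The mutual information of Brownian motion at two times bounds the excess by the entropy.

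When we linearize around Euclidean space, the Bochner measure has two parts. One is smooth and decays after a change of gauge. The other is a defect measure, which we show is still visible at every smaller scale. This gives
$$e(x,\theta r)\le C\theta^4e(x,r)+C\theta^{-n}\lambda^{-2}r^{-n-2}\int_{Q(x,r)}e(\cdot,\lambda r)\,dm ,$$
with $C$ *independent of $\lambda$*. For small $\lambda$, the right side is a contraction in any norm that weights the excess by $r^{-\gamma}$ with $2<\gamma<3$. Condition (W4) makes one such norm finite, and pointwise decay follows.

The scheme of excess decay is that of De Giorgi, Allard and Brakke. Splitting maps and their linear renormalization come from Cheeger–Colding [CC] and Cheeger–Naber [CN]. For smooth flows, the identity relating Nash entropy and Fisher information is due to Bamler [B1], and Chow–Koirala [CK] use it to construct splitting maps. Lemma 2.9 is a nonsmooth version of this construction.

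**Outline.** Section 2 develops calculus on $\mathcal X$. Section 3 studies regions of small entropy. Section 4 proves the decay of the excess. Section 5 proves Theorems 1.2 and 1.3. The appendix proves Theorem 1.4.

## 2 Stochastic calculus on metric flows

Sections 2 and 3 use only (W1)–(W3). Constants $C,c>0$ depend only on $n,H,\Lambda,T$ unless indicated otherwise. We freely translate in time and rescale parabolically. Rescaling the length $r$ to $1$ preserves the hypotheses and changes $e^{\Lambda(t-s)}$ to $e^{\Lambda r^2(t-s)}$. Brownian motion from $x$ is the Markov process $X_s\in\mathcal X_s$, $s\le\mathfrak t(x)$, with transition kernels $\nu$.

### 2.1 The carré du champ

A function is **caloric** (from time $s$) if it equals $P_sf$ with $f$ bounded and Borel. Such a function is Lipschitz on later slices. A bounded function $v$ is **subcaloric** if $v\le P_rv$ for all $r$, and **supercaloric** if $v\ge P_rv$.

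By (W1), $P_s$ does not increase Lipschitz constants. Hence $W_1(\nu_{x;s},\nu_{y;s})$ is nondecreasing in $s$. This gives the triangle inequality for $\varrho$, and $\varrho\le d_t$ on $\mathcal X_t$.

**Lemma 2.1 (Reverse Poincaré inequality).** *For $x,y\in\mathcal X_t$, $d=d_t(x,y)$ and $\tau=t-s>0$,*
$$|P_sf(y)-P_sf(x)|^2\le(e^{d^2/2\tau}-1)\mathrm{Var}_{x;s}(f),\qquad (P_sf(y))^2\le e^{d^2/2\tau}P_sf^2(x).$$

*Proof.* By the definition of a metric flow, $\nu_{y;s}(A)\le\Phi(\Phi^{-1}(\nu_{x;s}(A))+d/\sqrt\tau)$. So $\nu_{y;s}=L\,\nu_{x;s}$, and
$$\int(L-a)_+\,d\nu_{x;s}=\sup_A\big(\nu_{y;s}(A)-a\,\nu_{x;s}(A)\big)$$
is at most the same quantity for two Gaussians of variance $2\tau$ whose means differ by $d$. Integrating over $a>0$ gives $\int L^2d\nu_{x;s}\le e^{d^2/2\tau}$. Now apply Cauchy–Schwarz. ∎

**Lemma 2.2 (Carré du champ).** *Let $v$ be caloric from time $s_0$, let $s_0<s<t$ and $x\in\mathcal X_t$. The limit*
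$$\Gamma(v)(x)=\lim_{h\downarrow0}\mathrm{Var}_{x;t-h}(v)/2h$$
*exists and is a nonnegative quadratic form in $v$. Moreover:*

* *(a) $\mathrm{Var}_{x;s}(v)=2\int_s^tP_r\Gamma(v)(x)\,dr$.*
* *(b) $\sqrt{\Gamma(v)}$ and $\Gamma(v)$ are subcaloric, and $P_r\Gamma(v)(x)\downarrow\Gamma(v)(x)$ as $r\uparrow t$.*
* *(c) $|\nabla v|^2\le\Gamma(v)\le\mathrm{Lip}(v|_{\mathcal X_{s_0}})^2$.*

*Proof.* Let $\phi(r)=P_rv^2(x)$. For $r_1<r_2$ we have $\phi(r_1)-\phi(r_2)=P_{r_2}[\mathrm{Var}_{\cdot\,;r_1}(v)](x)$. Lemma 2.1 and (W1) therefore give
$$P_{r_2}|\nabla v|^2(x)\le\frac{\phi(r_1)-\phi(r_2)}{2(r_2-r_1)}\le P_{r_1}|\nabla v|^2(x).$$
Thus $\phi$ is convex, the limit exists, and (c) holds. By bounded convergence, the left derivative of $\phi$ is $-2P_r\Gamma(v)(x)$. This proves (a) and the claims on $\Gamma$ in (b). Finally let $w=P_s\sqrt{\Gamma(v)}$. Then $|\nabla v|\le w$ by (W1), so $\Gamma(v)(x)\le\lim_hP_{t-h}w^2(x)=w(x)^2$. ∎

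Applying (W1) to $(v-v(x))^2$ shows that the fourth moment of $v-v(x)$ under $\nu_{x;t-h}$ is $O(h^2)$. Taylor expansion then gives **Itô's formula**: for a caloric map $v$ and $\psi\in C^{2,1}$,
$$\lim_{h\downarrow0}h^{-1}\big(P_{t-h}\psi(v,\mathfrak t)-\psi(v,\mathfrak t)\big)(x)=\partial_{ij}\psi\;\Gamma(v^i,v^j)(x)-\partial_t\psi. \tag{2.1}$$
The difference quotients are bounded, so (2.1) can be integrated along Brownian motion.

Taking $\psi=e^{\lambda v}$ gives $P_se^{\lambda f}\le e^{\lambda P_sf+\lambda^2(t-s)}$ for bounded $1$-Lipschitz $f$. Call $w\in\mathcal X_{t-\tau}$ a **center** of $x\in\mathcal X_t$ if $\int d^2(w,\cdot)\,d\nu_{x;t-\tau}\le H\tau$. Centers exist and satisfy $\varrho(x,w)\le C\sqrt\tau$. Hence
$$\nu_{x;t-\tau}\{d(w,\cdot)\ge r\}+\nu_{x;t-\tau}\{\varrho(x,\cdot)\ge r\}\le Ce^{-cr^2/\tau}. \tag{2.2}$$

### 2.2 Local estimates

**Lemma 2.3 (Change of base point).** *Let $\varrho(x,y)<r$ and $t_1=t^+-r^2$, and suppose that $t_1-s\ge Cr^2$. Then*
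$$|P_sf(y)-P_sf(x)|^2\le C\frac{r^2}{t_1-s}\mathrm{Var}_{x;s}(f), \tag{2.3}$$
$$P_{t_1}\big[(P_sf)^2\big](y)\le CP_sf^2(x). \tag{2.4}$$

*Proof.* By (2.2), both $\nu_{x;t_1}$ and $\nu_{y;t_1}$ have Gaussian tails at scale $r$ around a common point. Apply Lemma 2.1 to $w'\sim\nu_{x;t_1}$ and $w\sim\nu_{y;t_1}$. For (2.3), use Cauchy–Schwarz and $\int\mathrm{Var}_{w';s}(f)\,d\nu_{x;t_1}\le\mathrm{Var}_{x;s}(f)$. For (2.4), Jensen's inequality in $w'$ gives
$$(P_sf(w))^2\le P_sf^2(x)\exp\int \frac{d^2(w,w')}{2(t_1-s)}\,d\nu_{x;t_1}(w'),$$
and we integrate in $w$. ∎

**Lemma 2.4 (Localization).** *Let $v$ be caloric from time $s$, let $x\in\mathcal X_t$, and suppose that $f=v$ on $Q(x,r)\cap\mathcal X_s$. Then*
$$|v(x)-P_sf(x)|\le Ce^{-cr^2/(t-s)}\Big(\sup_{Q(x,2r)\cap\{s\le\mathfrak t\le t\}}|v|+\sup|f|\Big).$$

*Proof.* Observe $X$ on a time grid of mesh $h$, and stop it when it first leaves $Q(x,r)$. By (2.2) and Ottaviani's maximal inequality, this happens with probability at most $Ce^{-cr^2/(t-s)}$. The stopped process lies outside $Q(x,2r)$ with probability $O(h^{-1}e^{-cr^2/h})$. Apply optional stopping to the bounded martingale $v(X)$ and let $h\to0$. ∎

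Combining this with (2.3), for every $\eta>0$ we find $\kappa>0$ such that caloric functions satisfy
$$|v-v(x)|\le\eta\sup_{Q(x,r)}|v|\quad\text{on }Q(x,\kappa r). \tag{2.5}$$

**Lemma 2.5 (Volume).** *If $r^2\le c\,\mathfrak t(x)$, then $m_t(Q(x,r))\le Cr^n$ for all $t$, and $cr^{n+2}\le m(Q(x,r))\le Cr^{n+2}$.*

*Proof.* The lower bound follows from (2.2) and the bound on $K$. For the upper bounds, let $\tau=Lr^2$ with $L$ large and $s=\mathfrak t(x)-\tau$. The nonnegative function $\log(\Lambda\tau^{-n/2}/K(x;\cdot))$ has $\nu_{x;s}$-mean at most $C$, by (W3). So the set $A=\{K(x;\cdot)\ge c\tau^{-n/2}\}\subset\mathcal X_s$ has $\nu_{x;s}(A)\ge\frac12$ and $m_s(A)\le C\tau^{n/2}$. By (2.3), $P_s1_A\ge\frac14$ on $Q(x,r)$. Now use the second part of (W2). ∎

**Lemma 2.6 (Approach from the future).** *Let $y\in\mathcal X_t$ and $\eta>0$. For all small $h>0$, some $z\in\mathcal X_{t+h}$ has a center in $B(y,\eta)\subset\mathcal X_t$.*

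*Proof.* Fix a later point $o$. By full support, $p=\nu_{o;t}(B(y,\eta/2))>0$. Some $z\in\mathcal X_{t+h}$ then has $\nu_{z;t}(B(y,\eta/2))\ge p$. Its centers lie within $\sqrt{Hh/p}$ of this ball. ∎

### 2.3 Splitting maps and mutual information

For a vector valued caloric map $v$ starting before time $s$, define
$$G=G^v=\big(\Gamma(v^i,v^j)\big),\qquad \Pi_s[v]=P_sG-G .$$
The matrix $\Pi_s[v]$ is nonnegative, supercaloric, quadratic in $v$, and nonincreasing in $s$. If $G(x)=I$ and $|\xi|=1$, then Lemma 2.2(b) gives
$$P_s\big(\sqrt{\Gamma(\xi\cdot v)}-1\big)^2(x)\le \mathrm{tr}\,\Pi_s[v](x). \tag{2.6}$$

Let $F_s(x)=-\mathcal N_x(\mathfrak t(x)-s)$. By (W2) and (W3), $0\le F_s\le C$. For $s<r<t=\mathfrak t(x)$, let $\mathcal I=\mathbb E_x\,\mathrm{KL}(\nu_{X_r;s}\,\|\,\nu_{x;s})\geq 0$ be the mutual information of $X_r$ and $X_s$. Directly from the definitions,
$$F_s(x)-P_rF_s(x)=\tfrac n2\log\tfrac{t-s}{r-s}-\mathcal I. \tag{2.7}$$
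We write $\mathsf k$ for the Euclidean heat kernel and $\|\cdot\|$ for total variation.

**Lemma 2.7 (Gaussian limits).** *In a sequence of rescaled flows, let $\mathfrak t(y_j)\to t>r>s$. Let $v_j$ be caloric maps into $\mathbb R^\ell$ with $v_j(y_j)=0$, $G^{v_j}(y_j)=I$ and $\mathrm{tr}\,\Pi_s[v_j](y_j)\to0$. For Brownian motion from $y_j$, the pair $(v_j(X_r),v_j(X_s))$ converges in law, with second moments, to the corresponding pair for Euclidean Brownian motion. Moreover,*
$$\liminf\mathcal I_j\ge\tfrac\ell2\log\tfrac{t-s}{r-s}.$$
*If $\mathcal I_j$ converges to this bound, then with $q(a,b)=\mathsf k(a,r;b,s)/\mathsf k(0,t;b,s)$,*
$$\big\|\nu_{X_r;s}-q(v_j(X_r),v_j(\cdot))\,\nu_{y_j;s}\big\|\to0\quad\text{in probability}.$$

*Proof.* By (2.6), $G^{v_j}\to I$ in $L^1$ along Brownian motion. Convergence in law follows from (2.1) applied to complex exponentials. Convergence of second moments follows from Lemma 2.2(a).

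Let $Z_j(a)=\int q(a,v_j)\,d\nu_{y_j;s}$. Then $Z_j\to1$ locally uniformly, and $\log Z_j\le C(1+|a|^2)$, with $C$ depending on the times. Writing $Y=v_j(X)$, we have
$$\mathbb E\,\mathrm{KL}\big(\nu_{X_r;s}\,\big\|\,Z_j(Y_r)^{-1}q(Y_r,v_j)\nu_{y_j;s}\big)=\mathcal I_j-\mathbb E\log q(Y_r,Y_s)+\mathbb E\log Z_j(Y_r).$$
Since $\log q$ is a quadratic polynomial, $\mathbb E\log q\to\frac\ell2\log\frac{t-s}{r-s}$. The last term has nonpositive upper limit, and the left side is nonnegative. The claims follow, the last one by Pinsker's inequality. ∎

**Lemma 2.8 (Dimension).** *At every point, the form $\Gamma$ has rank at most $n$.*

*Proof.* Suppose that $G^v(x)=I$ for a map $v$ into $\mathbb R^{n+1}$. By Lemma 2.2(b), Lemma 2.7 applies to blow-ups of $v$ at $x$. But (2.7) gives $\mathcal I\le\frac n2\log\frac{t-s}{r-s}+C$. This is a contradiction for $r$ close to $s$. ∎

In particular, if $v$ maps into $\mathbb R^n$ and $G^v(x)$ is invertible, then for every caloric map $w$ there is a matrix $A$ with $G^{w-Av}(x)=0$. We define
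$$D(y,\rho)=\min\Big\{1,\ \inf\big\{\mathrm{tr}\,\Pi_{\mathfrak t(y)-\rho^2}[v](y):\ v\text{ caloric into }\mathbb R^n,\ G^v(y)=I\big\}\Big\}.$$

**Lemma 2.9 (Entropy and splitting maps).** *Let $x\in\mathcal X_t$.*

* *(a) We have $\mathcal I\le\frac n2\log\frac{t-s}{r-s}$, that is, $F_s$ is supercaloric.*
* *(b) Let $s+2\rho^2\le t_1<t_2<t$. Suppose that $D(\cdot,\rho)\ge d$ on a Borel set $B$ with $\nu_{x;r}(B)\ge\frac12$ for all $r\in(t_1,t_2)$. Then $F_s(x)\ge\frac d{16}\log\frac{t_2-s}{t_1-s}$.*
* *(c) If $\kappa\le c$ and $\varrho(x,y)<\kappa\sqrt{t-s}$, then $F_s(y)\le F_s(x)+C\sqrt\kappa$.*

*Proof.* Let $\{A_k\}$ be a finite Borel partition of $\mathcal X_s$, and put $p_k=P_s1_{A_k}$. The number $\mathcal I$ is the supremum, over such partitions, of $\sum_k[P_r(p_k\log p_k)-p_k\log p_k](x)$. Apply (2.1) to $(p+\epsilon)\log(p+\epsilon)$ and let $\epsilon\to0$. This bounds the sum by
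$$\int_r^tP_{r'}\Big[\sum_k\Gamma(p_k)/p_k\Big](x)\,dr'.$$

Fix $y$ at time $s+\sigma$. The sum $\sum_k\Gamma(p_k)(y)/p_k(y)$ is the trace of the form $f\mapsto\Gamma(P_sf)(y)$ on the span of the $1_{A_k}$ in $L^2(\nu_{y;s})$. By Lemmas 2.2 and 2.8, its eigenvalues are $\lambda_1/2\sigma,\dots,\lambda_n/2\sigma$ and zeros, with $0\le\lambda_i\le1$.

Let $d'=n-\sum\lambda_i$. If $d'\le\frac12$, the eigenfunctions give a map $v$ with $G^v(y)=I$ and $\mathrm{Var}_{y;s}(v^i)=2\sigma/\lambda_i$. By Lemma 2.2(a),
$$\tfrac12\mathrm{tr}\,\Pi_{s+\sigma/2}[v](y)\le\sum_i(\lambda_i^{-1}-1)\le2d'.$$
So $D(y,\sqrt{\sigma/2})\le4d'$, and this is trivial if $d'>\frac12$. Therefore
$$\sum_k\Gamma(p_k)(y)/p_k(y)\le\frac{n-\frac14D(y,\sqrt{\sigma/2})}{2\sigma}.$$
Since $D$ is nondecreasing in the scale, (a) and (b) follow from (2.7).

For (c), let $r=t-\kappa(t-s)$. By (2.7), (2.3) and (a),
$$F_s(y)\le P_rF_s(y)+C\kappa\le P_rF_s(x)+C\sqrt\kappa\le F_s(x)+C\sqrt\kappa. \qquad∎$$

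## 3 Regions of small entropy

### 3.1 The Euclidean limit

We call $(x,r)$ **$\delta$-flat** if $\mathfrak t(x)\ge4(r/\delta)^2$ and $|\mathcal N_y((r/\delta)^2)|\le\delta$ for all $y\in Q(x,r/\delta)$. By (W3), $(y,\rho)$ is then $\delta$-flat for all $y\in Q(x,r/2\delta)$ and $\rho\le r/2$. By Lemma 2.9(c), for every $\delta$ there is $\varepsilon$ such that
$$|\mathcal N_x(r^2)|\le\varepsilon\quad\Longrightarrow\quad(x,\varepsilon r)\text{ is }\delta\text{-flat}. \tag{3.1}$$

A **flat sequence** consists of rescaled flows with points $x_j$ at time $0$ such that $(x_j,1)$ is $\delta_j$-flat and $\delta_j\to0$. Along it, the factor $e^{\Lambda(t-s)}$ in (W2) tends to $1$. All limits are taken along a fixed nonprincipal ultrafilter. A sequence $y_j$ is **bounded** if $\lim\varrho(x_j,y_j)<\infty$. For $p=(a,t)\in\mathbb R^n\times\mathbb R$ we put $|p|=\max(|a|,|t|^{1/2})$, and we denote the balls of this distance by $\mathsf B(p,r)$.

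**Proposition 3.1 (Euclidean limit).** *Along a flat sequence there are caloric maps $u_j$ into $\mathbb R^n$, with starting times tending to $-\infty$, for which $U(y_j)=\lim(u_j(y_j),\mathfrak t(y_j))$ satisfies $U(x_j)=0$ and the following, for all bounded sequences.*

* *(a) If $s_j\to s<\lim\mathfrak t(y_j)$, the law of $u_j$ under $\nu_{y_j;s_j}$ converges to $\mathsf k(U(y_j);\cdot,s)\,da$.*
* *(b) $c\lim\varrho(y_j,z_j)\le|U(y_j)-U(z_j)|\le C\lim\varrho(y_j,z_j)$.*

*Consequently every point $(a,s)$ with $s$ as in (a) is the limit of a bounded sequence in the slices at times $s_j$.*

*Proof. Step 1: coordinates.* Put $L_j=\delta_j^{-1/8}$ and $\sigma_j=-L_j^2/2$. Let $y_j$ be bounded, at time $t_j$. Apply Lemma 2.9(b) with
$$\rho=L_j,\qquad s=t_j-4L_j^2,\qquad (t_1,t_2)=(t_j-2L_j^{-2},\,t_j-L_j^{-2}),\qquad B=Q(y_j,C/L_j).$$
This gives $y_j'\in B$ with $D(y'_j,L_j)\le CL_j^4\delta_j$. So there are caloric maps $u_j'$ with
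$$u'_j(y_j')=0,\qquad G^{u_j'}(y_j')=I,\qquad \mathrm{tr}\,\Pi_{\sigma_j}[u_j'](y_j')\to0 .$$
By Lemma 2.9(a), all conclusions of Lemma 2.7 hold for $(y_j',u_j')$. Let $(x_j',u_j)$ be the pair obtained from $x_j$.

For $|\xi|=1$ we have $\sqrt{\Gamma(\xi\cdot u_j)}\le1+P_{\sigma_j}|\sqrt{\Gamma(\xi\cdot u_j)}-1|$. Hence (2.4) and (2.6) give $\lim P_s\Gamma(\xi\cdot u_j)(y_j)\le1$ for every $s$ and every bounded $y_j$. With (2.3) and Lemma 2.2(a), this proves the upper bound in (b).

*Step 2: comparison of coordinates.* For fixed very negative $s$, (2.3) shows that $\nu_{x_j';s}$ and $\nu_{y_j';s}$ overlap by a definite amount. So there is a bounded sequence $w_j$ at which both $u_j$ and $u_j'$ satisfy $G\to I$ and $\Pi_{\sigma_j}\to0$.

By Lemma 2.8, we can choose $A_j$ such that $f_j=u_j-A_ju_j'$ has $G^{f_j}(w_j)=0$. Then $\lim A_j$ is orthogonal, and $P_{\sigma_j}G^{f_j}(w_j)=\Pi_{\sigma_j}[f_j](w_j)\to0$. By (2.4) applied to $\sqrt{\Gamma(f_j^i)}$, we get $P_sG^{f_j}(y_j')\to0$ for every $s$. Thus the variance of $f_j$ under $\nu_{y_j';s}$ tends to zero.

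The conclusions of Lemma 2.7 therefore pass from $u_j'$ to $u_j$, and by (2.3) from $y_j'$ to $y_j$. This proves (a). It also shows, for $s<r<\lim t_j$, that
$$\|\nu_{w;s}-q_w\,\nu_{y_j;s}\|\to0\ \text{ in probability for }w\sim\nu_{y_j;r},\qquad q_w=\frac{\mathsf k(u_j(w),r;u_j(\cdot),s)}{\mathsf k(U(y_j);u_j(\cdot),s)}. \tag{3.2}$$

*Step 3: no branching.* Suppose that $U(y_j)=U(z_j)=(a,t)$. The function
$$\Delta(s)=\lim\sup_A|\nu_{y_j;s}(A)-\nu_{z_j;s}(A)|$$
is nondecreasing, and by (2.3) it is less than $1$ for very negative $s$. If $\Delta(r)<1$ and $s<r$, then (3.2) holds for both sequences at common bounded points $w_j$. Since $q_{w_j}$ is bounded below where $u_j$ is bounded, it follows that $\Delta(s)=0$. So either $\Delta\equiv0$, or $\Delta$ jumps from $0$ to $1$ at some time $r^*<t$.

Consider the second case. Let $\rho_sm_s=\frac12(\nu_{y_j;s}+\nu_{z_j;s})$ and $S(s)=-\int\rho_s\log\rho_s\,dm_s$. For $s<r$, Jensen's inequality and (W2) give
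$$S(r)-S(s)=\mathbb E\log\frac{\rho_s(X_s)}{\rho_r(X_r)}\le\log\int P_s\rho_s\,dm_r\le o(1).$$
On the other hand, the Nash entropies at $y_j$ and $z_j$ tend to zero. For $s<r^*<r$ this gives
$$\lim\,(S(r)-S(s))=\log2-\tfrac n2\log\tfrac{t-s}{t-r},$$
which is positive when $s$ and $r$ are close. Hence $\Delta\equiv0$, and then $\varrho(y_j,z_j)\to0$ by (2.2).

*Step 4: the lower bound.* Let $|U(y_j)-U(z_j)|=\lambda>0$, and let $s$ be $\lambda^2$ before the earlier of the two limit times. The two Gaussians in (a) overlap by a definite amount. By (2.2), there are $w_j\in Q(y_j,C\lambda)$ and $w_j'\in Q(z_j,C\lambda)$ at time $s$ with $U(w_j)=U(w_j')$. Step 3 gives $\lim\varrho(y_j,z_j)\le2C\lambda$. The final assertion follows from (a), (b) and a diagonal argument. ∎

### 3.2 Successors and the Harnack inequality

Let $A_0=2/c$, with $c$ from Proposition 3.1(b). A **successor** of $y$ at scale $\rho$ is a point $y^+\in Q(y,A_0\rho)$ with $\mathfrak t(y^+)=\mathfrak t(y)+\rho^2$.

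**Lemma 3.2 (Successors).** *For every $A$ there is $\delta$ with the following property. If $(z,r)$ is $\delta$-flat, $y\in Q(z,Ar)$ and $\mathfrak t(y)\le\mathfrak t(z)-r^2$, then $y$ has successors at all scales $\rho\le r/2$.*

*Proof.* We may assume that $A\ge A_0$. For $r/4\le\rho\le r/2$ the claim follows from Proposition 3.1 by contradiction. A successor $y^+$ at such a scale lies in $Q(z,(A+A_0)r)$, so $(y^+,\rho)$ is $\delta$-flat and can take the place of $(z,r)$. All further successors lie in the same ball, and we conclude by induction. ∎

We call $(x,r)$ **$\delta$-good** if it is $\delta$-flat and every point of $Q(x,r/\delta)$ has successors at all scales up to $r/\delta$. Goodness passes to nearby points and smaller scales just as flatness does. Along a good sequence, $U$ maps onto $\mathbb R^{n+1}$.

**Lemma 3.3 (Harnack inequality).** *For every $R\ge1$ there are $C_R,\delta_R$ with the following property. Let $(x,1)$ be $\delta_R$-good, and let $y,z\in Q(x,R)$ with $\mathfrak t(z)\ge\mathfrak t(y)+1/R$. If $v\ge0$ is caloric from time $\mathfrak t(y)-1/R$, then $v(y)\le C_Rv(z)$.*

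*Proof.* By Proposition 3.1, for every $L$ there is $c_L>0$ such that, for sufficiently flat $(w,\rho)$,
$$\nu_{w';\mathfrak t(w)}(Q(w,\rho))\ge c_L\quad\text{whenever }w'\in Q(w,L\rho),\ \ \mathfrak t(w')\ge\mathfrak t(w)+\rho^2/L. \tag{3.3}$$
Fix $\rho_0\ll R^{-1/2}$. Given $w_0\in Q(y,\rho_0)$ and $\rho\le\rho_0$, let $w_{k+1}$ be a successor of $w_k$ at scale $2^k\rho$. Stop when $2^k\rho\geq\rho_0$. Apply (3.3) at each step, and finally with $w'=z$. This gives
$$\nu_{z;\mathfrak t(w_0)}(Q(w_0,\rho))\ge c_R\rho^N$$
for some fixed $N$.

Choose $w\in Q(y,\rho_0)$ at which $(\rho_0-\varrho(w,y))^Nv(w)$ is at least half its supremum, and put $\rho=(\rho_0-\varrho(w,y))/2$. Then $v\le2^{N+1}v(w)$ on $Q(w,\rho)$. By (2.5), $v\ge v(w)/2$ on $Q(w,\kappa\rho)$. Hence $v(z)\ge\frac12c_R(\kappa\rho)^Nv(w)\ge C_R^{-1}v(y)$. ∎

### 3.3 Limits of caloric functions

Fix a good sequence and a bounded sequence $z_j$ with limit time $t_0>s_0$. Suppose that caloric functions $v_j$ are bounded along every bounded sequence with limit time in $(s_0,t_0)$. By (2.5) and Proposition 3.1(b), the formula $v(U(y_j))=\lim v_j(y_j)$ defines a continuous function $v$ on $\mathbb R^n\times(s_0,t_0)$. By Lemma 2.4 and Proposition 3.1(a), it satisfies the local Gaussian mean value property over time $\tau$ up to an error $O(e^{-c/\tau})$. So $v$ solves the heat equation.

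By Lemma 3.3, this applies whenever $v_j\ge0$ is caloric from time $s_0$ and $v_j(z_j)$ is bounded. We write $\mathsf P_s$ for the Euclidean heat propagator. Recall Widder's theorem that nonnegative solutions are reproduced by $\mathsf P_s$ [Wa].

**Lemma 3.4 (Convergence of gradients).** *If $v_j$ is caloric from time $s_0$ and $P_{s_0}v_j^2(z_j)$ is bounded, then $v=\lim v_j$ exists. For $s>s_0$, we have $\lim P_s\Gamma(v_j)=\mathsf P_s|\nabla v|^2$ on $\mathbb R^n\times(s,t_0)$.*

*Proof.* We have $v_j^2\le P_sv_j^2\le P_{s_0}v_j^2$, so $v$ and $\lim P_sv_j^2$ exist. By Lemma 2.4, the latter takes the initial values $v^2$ continuously at time $s$. So it equals $\mathsf P_sv^2$. The functions $s\mapsto P_sv_j^2(y_j)$ are convex and have a differentiable limit. Hence their one-sided derivatives converge, which is the claim. ∎

By polarization, the same holds for $\Gamma(v_j,w_j)$.

**Lemma 3.5 (Defect measure).** *Let $\pi_j\ge0$ be supercaloric from time $s_0$, with $\pi_j(z_j)$ bounded. There is a Radon measure $\mu\ge0$ on $\mathbb R^n\times(s_0,t_0)$, depending linearly on $(\pi_j)$ and vanishing for caloric $\pi_j$, such that for $s_0<s<s'<t(p)<t_0$,*
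$$\int_{\{s<t<s'\}}\mathsf k(p;\cdot)\,d\mu\ \le\ \lim\,(P_{s'}\pi_j-P_s\pi_j)(p)\ \le\ \int_{\{s\le t\le s'\}}\mathsf k(p;\cdot)\,d\mu .$$

*Proof.* The nonnegative solutions $\pi^s=\lim P_s\pi_j$ exist and increase with $s$. Put $\pi(p)=\lim_{s\uparrow t(p)}\pi^s(p)$. By Widder's theorem and monotone convergence, $\mathsf P_{s_1}\pi\le\pi^s\le\mathsf P_{s_2}\pi$ for $s_1<s<s_2$. So $\pi$ is a nonnegative supertemperature. Let $\mu=(\partial_t-\Delta)\pi$. The Riesz decomposition [Wa] gives $\mathsf P_{s'}\pi-\mathsf P_s\pi=\int_{\{s\le t<s'\}}\mathsf k\,d\mu$, and the claim follows. ∎

For $\pi_j=\mathrm{tr}\,\Pi_{s_0}[v_j]$ we write $\mu[v_j]$. Changing $s_0$ only changes $\pi_j$ by a caloric function. Since $\Pi$ is quadratic and supercaloric,
$$\mu[v_j+w_j]\le2\mu[v_j]+2\mu[w_j],\qquad\mu[A_jv_j]\le\lim|A_j|_{\rm op}^2\,\mu[v_j]. \tag{3.4}$$
For maps as in Lemma 3.4, the Euclidean Bochner formula gives
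$$\mu[v_j]=2|\nabla^2v|^2\,da\,dt. \tag{3.5}$$

## 4 Decay of the excess

### 4.1 The excess

Let $Q^+(x,r)=\{z\in Q(x,A_1r):\ r^2<\mathfrak t(z)-\mathfrak t(x)<2r^2\}$. By (2.2), we can fix $A_1$ so large that the following holds. If $x^+$ is a successor of $x$ at scale $2r$, then
$$\nu_{y;s}(Q^+(x,r))\ge\tfrac12\quad\text{for }y\in Q(x^+,r/2),\ \ r^2<s-\mathfrak t(x)<2r^2. \tag{4.1}$$

A caloric map $v$ into $\mathbb R^n$ is **$\epsilon$-splitting** at $(x,r)$ if some $z\in Q^+(x,r)$ satisfies
$$G^v(z)=I,\qquad\mathrm{tr}\,\Pi_{\mathfrak t(z)-4r^2}[v](z)<\epsilon .$$
Let $E_v(x,r)$ be the infimum of all $\epsilon$ such that $Av$ is $\epsilon$-splitting for some matrix $A$. The **excess** is
$$e(x,r)=\min\{1,\inf_vE_v(x,r)\}=\inf_{z\in Q^+(x,r)}D(z,2r).$$
It is upper semicontinuous in $x$.

**Lemma 4.1 (Entropy bounds the excess).** *If $(x,r)$ is sufficiently good, then*
$$e(x,r)\le Cr^{-n-2}\int_{Q(x,Cr)}|\mathcal N_y(16r^2)|\,dm(y).$$

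*Proof.* By (4.1) and Lemma 2.9(b), $e(x,r)\le C|\mathcal N_y(16r^2)|$ for all $y\in Q(x^+,r/2)$. Average over $y$, using Lemma 2.5. ∎

**Lemma 4.2 (Estimates for splitting maps).** *For every $R$ there are $C_R,\delta_R$ with the following property. Let $(x,1)$ be $\delta_R$-good with $\mathfrak t(x)=0$, and let $v$ be $\epsilon$-splitting at $(x,1)$, $\epsilon\le1$. If $y\in Q(x,R)$, $\mathfrak t(y)\le1-1/R$ and $-2\le s\le\mathfrak t(y)-1/R$, then*
$$|P_sG^v-I|(y)\le C_R\sqrt\epsilon,\qquad P_s\,\mathrm{tr}\,\Pi_{-2}[v](y)\le C_R\epsilon .$$
*If $\epsilon_j\to0$ along a good sequence, then $v_j-v_j(x_j)$ converges on $\mathbb R^n\times(-2,1)$ to an orthogonal linear map.*

*Proof.* The nonnegative caloric functions $P_s\mathrm{tr}\,\Pi_{-2}[v]$ and $P_{-2}(\sqrt{\Gamma(\xi\cdot v)}-1)^2$, $|\xi|=1$, are at most $\epsilon$ at $z$; for the second one use (2.6). Apply Lemma 3.3, and note that $P_sG=P_{-2}G-P_s\Pi_{-2}$.

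For the last claim, Lemmas 2.2(a) and 3.4 give a caloric limit $v$ with $\nabla v\,\nabla v^{\mathsf T}=I$. The Bochner formula forces $\nabla^2v=0$. ∎

### 4.2 Improvement of the excess

The following proposition is the main step. It is essential that $C_1$ does not depend on $\lambda$.

**Proposition 4.3 (Excess improvement).** *There is $C_1$ such that for all $\theta,\lambda\in(0,1/C_1)$ there is $\delta>0$ with the following property. Suppose that $(x,r)$ is $\delta$-good and*
$$E_v(x,r)<\epsilon\le\delta,\qquad\lambda^{-2}r^{-n-2}\int_{Q(x,r)}e(\cdot,\lambda r)\,dm<\epsilon'\le\delta .$$
*Then*
$$E_v(x,\theta r)\le C_1\theta^2\epsilon+C_1\theta^{-n}\epsilon',\qquad e(x,\theta r)\le C_1\theta^4\epsilon+C_1\theta^{-n}\epsilon'.$$

*Proof.* Fix $\theta$ and $\lambda$, and take a good sequence with $r=1$ and $\eta_j=\epsilon_j+\epsilon_j'\to0$. Put $\vartheta=\lim\epsilon_j'/\eta_j$. It suffices to show that
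$$\lim E_{v_j}(x_j,\theta)/\eta_j\le C\theta^2+C\theta^{-n}\vartheta,\qquad\lim e(x_j,\theta)/\eta_j\le C\theta^4+C\theta^{-n}\vartheta, \tag{4.2}$$
with $C$ independent of $\theta$ and $\lambda$. We may assume that $v_j$ is $\epsilon_j$-splitting.

*Step 1: linearization.* Consider any maps $v_j'$ that are $\beta_j\eta_j$-splitting at $(y_j,\rho)$, where $\rho\le1$ is fixed and $\beta=\lim\beta_j<\infty$. Let $q=U(y_j)$. By Lemma 4.2, after composing with Euclidean motions, $v_j'$ converges to the identity map of $\mathbb R^n$. The limit
$$h'=\lim\eta_j^{-1/2}(P_sG^{v_j'}-I)$$
exists, solves the heat equation, and does not depend on $s$. Let $\mu'=\mu[\eta_j^{-1/2}v_j']$. Lemma 4.2 at scale $\rho$, interior estimates and Lemma 3.5 give
$$|\nabla h'|\le C\sqrt\beta/\rho\ \text{ on }\mathsf B(q,\rho/2),\qquad\mu'(\mathsf B(q,\rho/2))\le C\beta\rho^n. \tag{4.3}$$

Apply this to $v_j$ with $\rho=1$, and call the results $h$ and $\mu$. In the same way, all derivatives of $h$ are bounded on $\mathsf B(0,\frac12)$, and
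$$\int_{\{|t|<1/4\}}\mathsf k\big((0,\tfrac12);\cdot\big)\,d\mu\le C. \tag{4.4}$$

*Step 2: gauge.* For a vector field $w$ on $\mathbb R^n$ and $S=\nabla w+\nabla w^{\mathsf T}$, the Koszul formula reads
$$2\partial_{kl}w^i=\partial_kS^{il}+\partial_lS^{ik}-\partial_iS^{kl}. \tag{4.5}$$
So $\nabla^2w\mapsto\nabla S$ is a linear isomorphism. Using combinations of the functions $e^{-|\xi|^2t}\cos(\xi\cdot a)$, choose a solution $w$ of the heat equation such that
$$\tilde h=h+\nabla w+\nabla w^{\mathsf T}\quad\text{satisfies}\quad\nabla\tilde h(0)=0 ,$$
and such that $w$ and its derivatives are bounded by $C$ for $t\geq-3$. Then $|\nabla\tilde h|(p)\le C|p|$ on $\mathsf B(0,\frac12)$.

Put $w_j=P_{-3}\big(w(u_j,-3)\big)$ and $\tilde v_j=v_j+\sqrt{\eta_j}\,w_j$. By Proposition 3.1(a), $w_j\to w$. By Lemma 3.4, the function associated to $\tilde v_j$ as in Step 1 is $\tilde h$. Since $\Gamma(w_j)\le C$ for $t\ge-2$, the maps $\tilde v_j$ satisfy the two bounds of Lemma 4.2 with $C\eta_j$ in place of $\epsilon$. In particular $\tilde\mu=\mu[\eta_j^{-1/2}\tilde v_j]$ satisfies (4.4).

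*Step 3: choice of the small scale maps.* Fix $c_0$ so that sequences with limit in $\mathsf B(0,2c_0)$ lie in $Q(x_j,\frac12)$, and let $\mathsf B_0=\mathsf B(0,c_0)$. Take a maximal $c\lambda$-separated subset of $\mathsf B_0$ and lift it to bounded sequences. By Proposition 3.1(b), balls of radius $c'\lambda$ around the lifts are disjoint. In each ball choose a point $x_{i,j}$ where $e(\cdot,\lambda)$ is at most its average.

If $c$ is small, the balls $\mathsf B_i=\mathsf B(q_i,\lambda/2)$, $q_i=U(x_{i,j})$, cover $\mathsf B_0$. By Lemma 2.5, there are $\beta_{i,j}\eta_j$-splitting maps at $(x_{i,j},\lambda)$ whose limits $\beta_i=\lim_j\beta_{i,j}$ satisfy
$$\lambda^n\sum_i\beta_i\le C\vartheta. \tag{4.6}$$

*Step 4: comparison.* Fix $i$. Let $v_j'$ be the corresponding maps, normalized as in Step 1, with limits $h'$ and $\mu'$. By Lemma 4.2 and Markov's inequality, there is a bounded sequence $y_j$ at time $t(q_i)+\lambda^2/2$ at which both $\tilde v_j$ and $v_j'$ satisfy
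$$\Pi_{s_0}=O(\eta_j),\qquad G=I+O(\sqrt{\eta_j}),\qquad s_0=t(q_i)-\lambda^2 .$$
These implicit constants may depend on $\lambda$; they are used only to obtain limits.

By Lemma 2.8 we can write
$$\tilde v_j=A_jv_j'+b_j+\sqrt{\eta_j}\,f_j,\qquad f_j(y_j)=0,\quad G^{f_j}(y_j)=0 .$$
At $y_j$ we have $G^{\tilde v_j}=A_jG^{v_j'}A_j^{\mathsf T}$, so $A_jA_j^{\mathsf T}=I+O(\sqrt{\eta_j})$. Also $P_{s_0}G^{f_j}(y_j)=\Pi_{s_0}[f_j](y_j)$ is bounded. By Lemmas 2.2(a) and 3.4, $f_j$ converges to a solution $f$ of the heat equation on a time strip containing $\mathsf B_i$. Since $\tilde v_j$ and $v_j'$ both converge to the identity, $A_j\to I$.

Now expand $G^{\tilde v_j}$ bilinearly, apply $P_s$, subtract $I$ and divide by $\sqrt{\eta_j}$. Lemma 3.4 gives
$$\tilde h=h'+\text{const}+\nabla f+\nabla f^{\mathsf T}.$$
By (4.5), $|\nabla^2f|\le C(|\nabla\tilde h|+|\nabla h'|)$. Together with (3.4) and (3.5), this yields
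$$\tilde\mu\le2\mu'+C\big(|\nabla\tilde h|^2+|\nabla h'|^2\big)\,da\,dt\quad\text{on }\mathsf B_i .$$
By (4.3), the terms involving $\mu'$ and $h'$ have mass at most $C\beta_i\lambda^n$ on $\mathsf B_i$. Summing with (4.6), we obtain
$$\tilde\mu\le C|\nabla\tilde h|^2\,da\,dt+\mu_{\rm def}\ \text{ on }\mathsf B_0,\qquad\mu_{\rm def}(\mathsf B_0)\le C\vartheta. \tag{4.7}$$

*Step 5: conclusion.* Let $x_j^+$ be a successor of $x_j$ at scale $2\theta$, and put $p^+=U(x_j^+)$, $s'=\frac32\theta^2$ and $s=s'-4\theta^2$. By Lemma 3.5,
$$\lim\eta_j^{-1}P_{s'}\mathrm{tr}\,\Pi_s[\tilde v_j](x_j^+)\le\int_{\{s\le t\le s'\}}\mathsf k(p^+;\cdot)\,d\tilde\mu .$$
On this strip $\mathsf k(p^+;\cdot)\le C\theta^{-n}$. On its part outside $\mathsf B_0$, we have $\mathsf k(p^+;\cdot)\le C\theta^4\,\mathsf k((0,\frac12);\cdot)$. By (4.4), (4.7) and $|\nabla\tilde h|\le C|p|$, the integral is at most $C\theta^4+C\theta^{-n}\vartheta$.

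By (4.1) and Markov's inequality, there is $z_j\in Q^+(x_j,\theta)$ at time $s'$ with
$$\lim\eta_j^{-1}\mathrm{tr}\,\Pi_s[\tilde v_j](z_j)\le C\theta^4+C\theta^{-n}\vartheta .$$
Moreover $G^{\tilde v_j}(z_j)=P_sG^{\tilde v_j}(z_j)-\Pi_s[\tilde v_j](z_j)\to I$. This proves the second estimate in (4.2). The first follows by repeating Steps 4 and 5 with $w=0$, using $|\nabla h|\le C$. ∎

### 4.3 Pointwise decay

Put $\gamma=2+2\min(\alpha,\frac14)$. Fix $\theta$ with $C_1\theta^{1/2}\le\frac14$. We choose $\lambda$ in the next proof, and then a small number $\delta_0$. From now on constants may depend on $\alpha,\theta,\lambda$, but not on $\delta_0$.

For the rest of this section and in Section 5.1, we assume after rescaling that
$$(x_0,2)\text{ is }\delta_0\text{-good},\qquad|\mathcal N_y(16)|\le\epsilon_0\le\delta_0\ \text{ on }Q(x_0,1/\delta_0),\qquad \epsilon_0>0. \tag{4.8}$$

**Proposition 4.4 (Decay).** *We have $e(x,r)\le C\epsilon_0r^\gamma$ for all $x\in Q(x_0,2)$ and $r\le1$.*

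*Proof.* By Lemma 4.1, $e(x,r)\le\epsilon_1:=C\epsilon_0$ for $x\in Q(x_0,10)$ and $r\le1$. For small $\delta_0$, Proposition 4.3 gives $e\le\mathcal Te$ on $Q(x_0,4)$, where
$$\mathcal Te(x,\theta r)=\theta^3e(x,r)+C_1\theta^{-n}\lambda^{-2}r^{-n-2}\int_{Q(x,r)}e(\cdot,\lambda r)\,dm .$$
Let $d(x)=(4-\varrho(x,x_0))_+$, and consider the barrier
$$b(x,r)=\epsilon_1\Big(\frac{4r}{\theta\,d(x)}\Big)^\gamma .$$
If $b(x,\theta r)<\epsilon_1$, then $r<d(x)/4$, so $d\ge\frac34d(x)$ on $Q(x,r)$. In that case Lemma 2.5 gives $\mathcal Tb(x,\theta r)\le\kappa_0\,b(x,\theta r)$, where
$$\kappa_0=\theta^{3-\gamma}+C\theta^{-n-\gamma}\lambda^{\gamma-2}$$
and $C$ is independent of $\lambda$. Since $2<\gamma\le\frac52$, we can fix $\lambda$ so that $\kappa_0\le\frac12$.

The function $e'=(e-b)_+$ therefore satisfies $e'\le\mathcal Te'$, and it vanishes for $r\geq\theta$ and outside $Q(x_0,4)$. By Lemma 4.1 and **(W4)**,
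$$M=\sup_rr^{-\gamma}\int e'(\cdot,r)\,dm<\infty .$$
Integrating $e'\le\mathcal Te'$ and using Lemma 2.5 gives $M\le\kappa_0M$, where we take $C$ in $\kappa_0$ large enough for both uses. Hence $M=0$.

So for every $r$, the claimed bound holds almost everywhere on $Q(x_0,3)$. Inserting it into the integral term gives $e(x,\theta r)\le\theta^3e(x,r)+C\epsilon_0r^\gamma$ for every $x\in Q(x_0,2)$. Iteration finishes the proof. ∎

**Lemma 4.5 (Hölder estimates).** *Let $x\in Q(x_0,1)$ and $r\le1$, and let $v$ be $\epsilon$-splitting at $(x,r)$ with $\epsilon=C\epsilon_0r^\gamma$. For $y,y'\in Q(x,r/2)$ and $\rho\le r$,*
$$|G^v(y)-I|\le C\sqrt\epsilon,\qquad\mathrm{tr}\,\Pi_{\mathfrak t(y)-\rho^2}[v](y)\le C\epsilon(\rho/r)^{3/2},$$
$$|G^v(y)-G^v(y')|\le C\sqrt\epsilon\,(\varrho(y,y')/r)^{3/4}.$$
*Moreover, for $k\ge1$ there is a matrix $A_k$ with $A_k^{\mathsf T}A_k=I+O(\sqrt\epsilon)$ such that $A_kv$ is $C\epsilon$-splitting at $(y,\theta^kr)$.*

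*Proof.* Put $\rho_k=\theta^kr$. Lemma 4.2, (4.1) and Markov's inequality give $E_v(y,\rho_1)\le C\epsilon$. By induction, the first estimate of Proposition 4.3 and Proposition 4.4 give
$$E_v(y,\rho_k)<\epsilon_k:=C\epsilon\,\theta^{3k/2}.$$
Choose $A_k$ so that $A_kv$ is $\epsilon_k$-splitting at $(y,\rho_k)$, and let $M_k=P_{\mathfrak t(y)-\rho_k^2}G^v(y)$. Lemma 4.2 at scale $\rho_k$ gives
$$A_kM_kA_k^{\mathsf T}=I+O(\sqrt{\epsilon_k}),\qquad0\le A_k(M_k-M_{k+1})A_k^{\mathsf T}\le C\epsilon_kI .$$
So $(1-C\epsilon_k)M_k\le M_{k+1}\le M_k$. At scale $r$, the same lemma gives $M_0=I+O(\sqrt\epsilon)$ and $M_0-M_1=O(\epsilon)$. Since $M_k\downarrow G^v(y)$, the first two estimates and the claim on $A_k$ follow.

Finally, Lemma 4.2 gives $|P_{\mathfrak t(y)-\rho_k^2}G^v(y')-M_k|\le C\sqrt{\epsilon_k}$ for $y'\in Q(y,\rho_k/2)$. Together with the second estimate at $y$ and $y'$, this gives the third. ∎

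## 5 Proof of the main theorems

### 5.1 Charts and the Ricci flow equation

Assume (4.8) with $\mathfrak t(x_0)=0$. Let $u$ be $C\epsilon_0$-splitting at $(x_0,1)$ with $u(x_0)=0$. Put $G=G^u$ and $\Psi=(u,\mathfrak t)$.

**Proposition 5.1 (Charts).** *If $\delta_0$ is small, then $\Psi$ maps a neighborhood of $x_0$ onto $\mathsf B(0,c)$ with bi-Lipschitz constant $C$. In this chart $G$ is smooth, and $\|G-I\|_{C^k}\le C_k\sqrt{\epsilon_0}$ for all $k$. The point $x_0$ is regular, the metric is $g=G^{-1}$, and $|\mathrm{Rm}|\le C\sqrt{\epsilon_0}$.*

*Proof.* We allow $c$ to decrease from step to step.

*Step 1: bi-Lipschitz bounds.* Let $y\in Q(x_0,\theta/4)$ and $k\ge1$. By Lemma 4.5 and the last claim of Lemma 4.2, as $\delta_0\to0$ the map $u$, rescaled at $(y,\theta^k)$, converges to a Euclidean motion. By Proposition 3.1 and contradiction, the following hold for small $\delta_0$.

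* $c\,\varrho(y,y')\le|\Psi(y)-\Psi(y')|\le C\varrho(y,y')$ for $y,y'\in Q(x_0,\theta/4)$.
* If $|p-\Psi(y)|\le\theta^k/2$, there is $y'\in Q(y,C\theta^k)$ at time $t(p)$ with $|p-\Psi(y')|\le\theta^{k+1}/2$.

Let $\mathsf B=\mathsf B(0,c)$ and $N=Q(x_0,\theta/4)\cap\Psi^{-1}(\mathsf B)$. Iterating the second property shows that $\Psi(N)$ is dense in every time slice of $\mathsf B$.

*Step 2: bijectivity.* Let $f$ be bounded and $1$-Lipschitz on $\mathcal X_t$, and let $v=P_tf$, so that $\Gamma(v)\le1$. By (2.3), $|v(y)-v(y')|\le C\varrho(y,y')$ whenever $\mathfrak t(y)-t\ge C\varrho(y,y')^2$. By chaining in $\mathsf B$, we get $v=\bar v\circ\Psi$ on $N\cap\{\mathfrak t>t\}$, where $\bar v$ is $C$-Lipschitz for the parabolic distance. So $\bar v$ extends continuously to time $t$.

For $y\in N\cap\mathcal X_t$, Lemma 2.6 gives later points $z$ with $\varrho(z,y)\to0$ and $v(z)\to f(y)$. Hence $f(y)=\bar v(\Psi(y))$. Taking $f$ to be a truncated distance function, we find
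$$d_t(y,y')\le C|u(y)-u(y')|\quad\text{on }N\cap\mathcal X_t .$$
So $\Psi$ is injective on $N$. Since $\mathcal X_t$ is complete, it is onto $\mathsf B$. We now identify $N$ with $\mathsf B$.

*Step 3: the heat equation and the metric.* By Lemma 4.5, $G$ is Hölder continuous and close to $I$. By (2.1) and (2.2), every caloric function is a viscosity solution of
$$\partial_tv=G^{ij}\partial_{ij}v. \tag{5.1}$$
Comparison with the classical solution of the Dirichlet problem shows that it is a classical solution and satisfies the Schauder estimates [Li]. By the definition of $\Gamma$, we get $\Gamma(v)=G^{ij}\partial_iv\,\partial_jv$.

Let $g=G^{-1}$. The function $\bar v$ of Step 2 has $|\nabla\bar v|_g\le1$, so $d_t\le d_{g_t}$ locally. Conversely, $|\nabla(\xi\cdot u)|^2\le G(\xi,\xi)$ by Lemma 2.2(c). So the $g_t$-length of a curve is at most its $d_t$-length. As $d_t$ is a length metric, $d_t=d_{g_t}$ locally.

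*Step 4: first derivatives.* Let $v$ be as in Lemma 4.5, with $x$ in the middle half of the chart. Near $x$, on every cylinder of radius $\rho\leq cr$, the function $G^v$ differs by at most $C\epsilon(\rho/r)^{3/2}$ from a solution of (5.1), namely $P_sG^v$ with $s$ about $4\rho^2$ earlier.

The difference of two such solutions at consecutive dyadic scales is again a solution, so the Schauder estimates apply to it. Summing over the scales gives $G^v\in C^{1,1/2}$, with scale invariant norm $\|G^v-I\|\le C\sqrt\epsilon$. In particular,
$$\|G-I\|_{C^{1,1/2}}\le C\sqrt{\epsilon_0},\qquad|\partial G^v|\le Cr^{\gamma/2-1}\ \text{ on }Q(x,cr). \tag{5.2}$$
The Christoffel symbols $\mathsf C^i_{kl}$ of $g$ are therefore Hölder continuous, and the Hessian of $u^i$ is $-\mathsf C^i$.

*Step 5: the Bochner identity.* Put $\mathcal Q^{ij}=2\langle\nabla^2u^i,\nabla^2u^j\rangle_g$. We claim that at every point $y$ of the chart, at time $t$,
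$$\Pi_{t-\tau}[u](y)=\tau\mathcal Q(y)+o(\tau). \tag{5.3}$$
Choose $r=\tau^{1/2-\zeta}$, with $\zeta>0$ so small that $r^\gamma=o(\tau)$. By Proposition 4.4, there is a $C\epsilon_0r^\gamma$-splitting map $v$ at $(y,r)$. Since $G^v=\partial v\,G\,\partial v^{\mathsf T}$, both $\partial v$ and its inverse are bounded on $Q(y,cr)$. The Koszul formula
$$2\nabla^2v^i(\nabla v^k,\nabla v^l)=\langle\nabla (G^v)^{ik},\nabla v^l\rangle+\langle\nabla (G^v)^{il},\nabla v^k\rangle-\langle\nabla (G^v)^{kl},\nabla v^i\rangle$$
and (5.2) show that $\nabla^2v=o(1)$ uniformly on $Q(y,cr)$.

Compose $v$ with an affine map, with bounded linear part, so that $f=u-v$ satisfies $f(y)=0$ and $\partial f(y)=0$. On $Q(y,cr)$ we then have $\partial_{kl}f^i=-\mathsf C^i_{kl}(y)+o(1)$. By (5.1), also $\partial_tf=\text{const}+o(1)$. Parabolic interpolation gives, for $p=(a,t')$ in a slightly smaller cylinder,
$$\partial_kf^i(p)=-\mathsf C^i_{kl}(y)(a-u(y))^l+o(1)\,|p-\Psi(y)| .$$

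Since $G^f(y)=0$, we have $\Pi_{t-\tau}[f](y)=P_{t-\tau}G^f(y)$. The caloric function $P_{t-\tau}G^f$ is bounded near $y$ by Lemma 4.5. So by Lemma 2.4, the region outside the cylinder contributes $O(e^{-cr^2/\tau})=o(\tau)$. Under $\nu_{y;t-\tau}$, the map $u$ has covariance $2\tau G(y)+o(\tau)$ and centered fourth moments $O(\tau^2)$. Hence
$$\Pi_{t-\tau}[f](y)=\tau\mathcal Q(y)+o(\tau).$$
On the other hand, $\Pi_{t-\tau}[v](y)=O(r^\gamma)=o(\tau)$ by Lemma 4.5. Now (5.3) follows from $u=f+v$ and Cauchy–Schwarz.

*Step 6: the equation.* By (5.3) and (2.1), each component of $G$ is a viscosity solution of
$$\partial_tG-G^{kl}\partial_{kl}G=-\mathcal Q. \tag{5.4}$$
The right side is Hölder continuous and quadratic in $\partial G$. Schauder theory and bootstrapping give smoothness and the stated bounds.

Put $\partial_{\mathfrak t}=\partial_t-G^{kl}\mathsf C^i_{kl}\partial_i$. Then (5.1) reads $\partial_{\mathfrak t}v=\Delta_gv$, and the parabolic Bochner formula gives
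$$(\partial_{\mathfrak t}-\Delta_g)G^{ij}=-\mathcal Q^{ij}-(\mathcal L_{\partial_{\mathfrak t}}g+2\,\mathrm{Ric})(\nabla u^i,\nabla u^j).$$
Comparing with (5.4), we conclude that $\mathcal L_{\partial_{\mathfrak t}}g=-2\,\mathrm{Ric}$. ∎

### 5.2 Regularity up to the final time

Proposition 5.1 applies only to points with successors. We now remove this restriction, with $\delta_0$ fixed; constants may depend on it.

Call $y$ **interior** if $(y,\rho)$ is $\delta_0$-good for some $\rho$. It then has a chart of size comparable to $\rho$, consisting of interior points. In this chart the worldline through $y$, that is, the integral curve of $\partial_{\mathfrak t}$, exists for time $c\rho^2$ in both directions and moves by at most $C\sqrt\tau$ in time $\tau$.

Put $\kappa=\delta_0/4$. Lemma 3.2 and Proposition 5.1 give the following statement.

> $(*)$ Given $A$ and $\eta$, let $\delta$ be small enough. If $(z,r)$ is $\delta$-flat, $y\in Q(z,Ar)$ and $\mathfrak t(y)=\mathfrak t(z)-r^2$, then $(y,\kappa r)$ is $\delta_0$-good and $|\mathrm{Rm}|(y)\le\eta r^{-2}$.

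*Proof of Theorem 1.2.* By (3.1) and rescaling, we may assume that $(x,100)$ is $\delta$-flat, with $\delta$ as small as we wish, and that $\mathfrak t(x)=0$. All points below lie at bounded distance from $x$.

*Step 1: worldlines.* Let $z$ be interior, and let $\gamma_z(\tau)$ be the point on its worldline at time $\mathfrak t(z)-\tau$. We claim that it exists for $\tau\le1$, and that $\varrho(z,\gamma_z(\tau))\le A_2\sqrt\tau$ for a fixed constant $A_2$.

For small $\tau$ this holds in the chart at $z$. Suppose that $\varrho(z,\gamma_z(\tau_0))\le A'\sqrt{\tau_0}$. By $(*)$, we can continue the worldline over $[\tau_0,2\tau_0]$ through a bounded number of charts of size comparable to $\sqrt{\tau_0}$. So it moves by at most $C\sqrt{\tau_0}$, where $C$ does not depend on $A'$ once $\delta$ is small. If $A'\geq C/(\sqrt2-1)$, the bound reproduces itself at $2\tau_0$. This proves the claim. By $(*)$, also $|\mathrm{Rm}|\le\eta/\tau$ along $\gamma_z$.

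*Step 2: $x$ is interior.* By Lemma 2.6 and $(*)$, there is an interior point $y\in\mathcal X_0$ with $d_0(x,y)<1$. Its worldline extends to an interior point at some small time $h>0$.

More generally, suppose that $y\in\mathcal X_0$ lies on the backward worldline of an interior point $z$ with $\mathfrak t(z)\in[h/2,h]$. For $\tau<h/4$, the closed ball of radius $c\sqrt\tau$ around $\gamma_z(\tau)$ is compact and consists of interior points. By Step 1 and $(*)$, their backward worldlines satisfy $|\mathrm{Rm}|\le\eta/(\mathfrak t(z)-\mathfrak t)$.

For small $\eta$, flowing this ball back to time $0$ therefore shrinks lengths by a factor no smaller than $(\tau/h)^{1/4}$. As $d_0$ is a length metric, the image contains $B(y,c\,\tau^{3/4}h^{-1/4})$. Every point of this last ball thus lies on the backward worldline of an interior point at time $\mathfrak t(z)-\tau$.

So we can advance along a curve from $y$ to $x$ by $c\,\tau^{3/4}h^{-1/4}$ at the cost of time $\tau$. The total cost is $O((h\tau)^{1/4})$, which is less than $h/4$ for small $\tau$. Hence $x$ lies on the backward worldline of an interior point. By Step 1 and $(*)$, $x$ is interior.

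*Step 3: the curvature bound.* The same argument applies to all points of $B(x,2)$. By completeness, $\bar B=\bar B(x,1)$ is compact. By Step 1, we have a smooth Ricci flow on $\bar B\times[-1,0]$ with $|\mathrm{Rm}|\le\eta/|t|$.

Let $(y,t)$ maximize $(1-d_0(x,y))^2|\mathrm{Rm}|(y,t)$, and suppose that the maximum is at least $16$. Put $M=|\mathrm{Rm}|(y,t)$. Then $|t|\le\eta/M$, and $|\mathrm{Rm}|\le2M$ on $B(y,M^{-1/2})\times[-1,0]$. Shi's local derivative estimates [Sh] give $|\partial_t|\mathrm{Rm}||\le CM^2$ on $\{y\}\times[-1/2M,0]$. Therefore
$$M\le|\mathrm{Rm}|(y,-\sqrt\eta/M)+C\sqrt\eta\,M\le C\sqrt\eta\,M ,$$
which is impossible for small $\eta$. So $|\mathrm{Rm}|\le64$ on $B(x,\frac12)\times[-1,0]$. Scaling back proves the theorem. ∎

### 5.3 The singular set

*Proof of Theorem 1.3.* Let $x\in\mathcal S$. By Theorem 1.2, $|\mathcal N_x(r^2)|>\varepsilon$ for all small $r$. By Lemma 2.9(c) and (W3), there is a fixed $\kappa>0$ such that $|\mathcal N_y(2r^2)|\ge\varepsilon/2$ on $Q(x,\kappa r)$.

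By (W4), the $\kappa r$-neighborhood of a bounded part of $\mathcal S$ therefore has measure $O(r^{2+2\alpha})$. Lemma 2.5 gives the covering bound. The same lemma shows that bounded parts of $\mathcal S\cap\mathcal X_t$ have $m_t$-measure $O(r^{2\alpha})$ for all small $r$, hence measure zero. Since the measures $\nu_{z;t}\ll m_t$ have full support, the closed set $\mathcal S\cap\mathcal X_t$ is nowhere dense. ∎

## Appendix A. Comparison with other notions

We prove Theorem 1.4. We use the following facts about smooth closed Ricci flows with $\mathcal N\ge-Y$ and a lower scalar curvature bound. They satisfy (W1) [HN], and (W2), (W3) and the concentration bound [B1]. With $\sigma=\mathfrak t-s$, they also satisfy [B1, Theorem 5.9]
$$(\partial_t-\Delta)F_s=\frac n{2\sigma}-\int|\nabla_x\log K|^2\,d\nu_{x;s}.$$

**Lemma A.1 (Entropy at smooth points).** *On such a flow, if $|\mathrm{Rm}|\le r^{-2}$ on $B(x,r)\times[t-r^2,t]$, then $|\mathcal N_{(x,t)}(\tau)|\le C(\tau/r^2)^2$.*

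*Proof.* We may assume that $r=1$ and that $\tau$ is small. Put $s=t-\tau$. By Shi's estimates and noncollapsing, the geometry is uniformly smooth on $B(x,\frac34)\times[s,t]$.

Let $y\in B(x,\frac12)$ be at time $s+\sigma$. Let $v$ be the heat flow of cut-off $g_s$-normal coordinates centered at $y$. Then $|\nabla v|\le C$ everywhere, and $|\nabla^2v|\le C(d(y,\cdot)+\sigma)$ near $y$ up to time $s+\sigma$. The Bochner formula, applied along Brownian motion stopped on leaving a small ball, gives $\mathrm{tr}\,\Pi_s[v](y)\le C\sigma^2$. So the covariance matrix $V$ of $v$ under $\nu_{y;s}$ is at most $2\sigma(G^v(y)+C\sigma^2I)$. By Bessel's inequality,
$$\int|\nabla_y\log K|^2\,d\nu_{y;s}\ge\mathrm{tr}\big(V^{-1}G^v(y)\big)\ge\frac n{2\sigma}-C\sigma .$$
Hence $(\partial_t-\Delta)F_s\le C\sigma$ on $B(x,\frac12)$. The function $F_s$ vanishes at time $s$ and is at most $Y$. Brownian motion from $x$ leaves the ball with probability $O(e^{-c/\tau})$. So $F_s(x)\le C\tau^2$. ∎

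*Proof of Theorem 1.4(1).* A smooth closed Ricci flow satisfies (W4) by Lemma A.1. Conversely, the heat flow determines both $g$ and $\partial_{\mathfrak t}$. So if a smooth family is a weak solution, Theorem 1.3 gives the Ricci flow equation on a dense set, and hence everywhere. ∎

*Proof of Theorem 1.4(2).* We use the following results of [B3, §2] on the limit.

* It is a concentrated metric flow with positive heat kernel on its regular part.
* Each slice is the completion of the length metric of its regular part, which has full measure.
* The convergence is smooth on the regular part, and Nash entropies converge.
* On the approximating flows, the curvature radius satisfies $\int r_{\rm Rm}^{-p}\,dg\,dt\le C$ for every $p<4$, on $P^*$-parabolic neighborhoods of bounded size.

We let $m_t$ be the Riemannian measure of the regular part. Then (W2) and (W3) pass to the limit. Lemma A.1 gives $|\mathcal N(\tau)|\le C(\tau/r_{\rm Rm}^2)^{p/2}$, so Fatou's lemma gives (W4) with $1+\alpha=p/2$.

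For (W1), let $f$ be bounded and Lipschitz, and let $v=P_sf$. On the regular part, $v$ is a smooth solution of the heat equation with bounded gradient, and it attains $f$ in $W^{1,2}_{\rm loc}$. Brownian motion from a regular point stays in the regular part [CH, Corollary 1.5]. Along it, Itô's formula shows that $|\nabla v|$ is a bounded submartingale and that $v$ has quadratic variation $2\int|\nabla v|^2$. This proves (W1) at regular points. The right sides in (W1) are continuous, and distances are computed by curves in the regular part. So (W1) holds everywhere. ∎

*Proof of Theorem 1.4(3).* Let $Y$ be the Brownian motion of the spacetime $\mathcal R$, started at $x$ and defined up to its explosion time. Caloric functions solve the heat equation on $\mathcal R$, so the transition kernels of $Y$ are dominated by $\nu$. Hence $F_s(Y)$, set to zero after explosion, is a nonnegative supermartingale by Lemma 2.9. As in Lemma 2.4, $Y$ almost surely stays at bounded $\varrho$-distance from $x$.

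Fix $0<a<b<\mathfrak t(x)$ and a bounded set $B$. Let $Z_\tau=\{y:|\mathcal N_y(\tau)|>\varepsilon\}$. On $Z_\tau\cap\{s+\tau\le\mathfrak t\le s+2\tau\}$ we have $F_s>\varepsilon$. So the probability that $Y_{s+2\tau}\in B$ and that $Y$ visits $Z_\tau$ in this time window is at most
$$\varepsilon^{-1}\int_BF_s\,d\nu_{x;s+2\tau}\le C\int_B|\mathcal N(2\tau)|\,dm_{s+2\tau}.$$
Sum over consecutive windows covering $[a,b]$, and average over their offset. By (W4), the total is $O(\tau^\alpha)$. Thus, almost surely, $Y$ avoids some $Z_\tau$ during $[a,b]$.

By Theorem 1.2, from any point outside $Z_\tau$ the process survives for time $c\tau$ with probability at least $\frac12$. By the strong Markov property and Lévy's zero-one law, it cannot explode while avoiding $Z_\tau$. So $Y$ does not explode at any positive time, and its transition kernels equal $\nu$.

Now let $f\in C_c^\infty(\mathcal R\cap\mathcal X_s)$. The gradient of $P_sf$ is bounded by Lemma 2.2(c). After stochastic parallel transport along $Y$ it is a local martingale, because $\mathcal R$ is a Ricci flow, and hence a martingale. This is the formula $\nabla_x\mathbb E_xF=\mathbb E_x\nabla^\parallel F$ for one-point cylinder functions. The induction on the number of points in the proof of the gradient formula in [HN, §4.1] uses only this case and the Markov property. It gives the formula for all cylinder functions, and (R2) follows. ∎
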